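\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage{booktabs,array}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em,itemsep=3pt}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\PP}{\mathbf P}
\newcommand{\LL}{\mathbf L}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\operatorname{Hom}}
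\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\tensorL}{\otimes^{\mathrm L}}

\title{Strong categorical Torelli for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^{M-1}$ be a smooth hypersurface of degree $d\geq3$ and dimension at least three. Outside ten families of small degree and dimension, we prove that $X$ is determined, among smooth hypersurfaces of all degrees and dimensions, by \emph{any} admissible subcategory of $\Db(X)$ whose Hochschild homology is not concentrated in degree zero. We then study the equivalences themselves when the Kuznetsov component is a Calabi--Yau category of dimension $c\geq3$. An equivalence is a composite of an isomorphism of hypersurfaces, rotations and shifts if and only if it carries a stability condition of Gepner type to one of Gepner type. For Fano hypersurfaces with $c\geq4$, every equivalence acts on primitive cohomology, up to sign, as a unique isomorphism of hypersurfaces.
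\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The reconstruction theorem of Bondal and Orlov \cite{BO01} has two parts. The derived category of a Fano variety determines the variety, and all its autoequivalences are the obvious ones. Both parts can be asked of a semiorthogonal component of the derived category.

For a smooth complex hypersurface $X\subset\PP^{M-1}$ of degree $3\leq d<M$, the usual choice is the Kuznetsov component
\[
 \Ku(X)=\langle\OO_X,\dots,\OO_X(M-d-1)\rangle^\perp\subset\Db(X).
\]
For $d=M$ we put $\Ku(X)=\Db(X)$. This category has a rotation functor $\rho$ with $\rho^d\simeq[2]$. If $M=md$, it is Calabi--Yau of dimension $c=m(d-2)$, and the Serre functor gives no information about $\rho$. All equivalences below are $\C$-linear equivalences of the natural dg enhancements. We call an equivalence $\Ku(X)\simeq\Ku(Y)$ \emph{standard} if it is isomorphic to $\varphi_*\rho^a[b]$ for a projective isomorphism $\varphi:X\to Y$ and integers $a,b$.

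\subsection{Previous results}
Huybrechts and Rennemo \cite{HR19} recovered the Jacobian ring from the pair $(\Ku(X),\rho)$. The rotation functor was removed under arithmetic conditions on $d$ and $M$ in \cite{Pir24,LZ25,LRZ26}. The closest work to ours is that of Lin and Zhang \cite{LZ26}. Comparing hypersurfaces of the same degree and dimension, they prove that $\Ku(X)$ determines $X$ for quartics in $\PP^{4k+1}$, which finishes the case $d\nmid M$. For $d\mid M$, cubic fourfolds excepted, they bound the number of partners of $X$. Using Voisin's generic Torelli theorem \cite{Voi22}, they show that $X$ is its only partner when $d$ is at least an inexplicit constant $d_0$. Ouchi treats quintic threefolds \cite{Ouc26}. Cubic fourfolds can have nonisomorphic partners \cite{Per21}.

Following Toda \cite{Tod14}, a stability condition $\sigma=(Z,\cP)$ on $\Ku(X)$ is of \emph{Gepner type} if
\[
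 \rho\,\cP(\phi)=\cP(\phi+2/d),\qquad Z(\rho E)=e^{2\pi i/d}Z(E).
\]
Our stability conditions satisfy the support property. Aravena, Liu and Tevelev \cite[Theorem~1.2]{ALT26} constructed one of Gepner type for every $X$ as above. For cubic fourfolds, Ouchi \cite{Ouc21} compared the automorphisms of $X$ with the autoequivalences fixing a stability condition, using the Mukai lattice.

\subsection{Main results}
Our first theorem weakens the hypothesis of categorical Torelli. The component is arbitrary, it need only embed in the derived category of the second hypersurface, and the degree and dimension of that hypersurface are not prescribed.

\begin{theorem}\label{thm:component}
Let $X$ be a smooth hypersurface of degree at least three and dimension at least three. Assume that $X$ is neither a cubic of dimension at most eight, nor a quartic or quintic of dimension at most four. Let $\cA\subset\Db(X)$ be an admissible subcategory with $\HH_j(\cA)\neq0$ for some $j\neq0$. If $Y$ is any smooth hypersurface and $\cA$ is equivalent to an admissible subcategory of $\Db(Y)$, then $X$ and $Y$ are projectively isomorphic.
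\end{theorem}

Some condition on $\cA$ is needed, since every Fano hypersurface carries an exceptional object. Taking $\cA=\Ku(X)$ when $d\mid M$, and quoting \cite{LRZ26,LZ26} when $d\nmid M$, gives the following.

\begin{corollary}\label{cor:torelli}
Let $3\leq d<M$ and $(d,M)\neq(3,6),(3,9)$. Smooth hypersurfaces of degree $d$ in $\PP^{M-1}$ with equivalent Kuznetsov components are projectively isomorphic.
\end{corollary}

Thus the conclusion of \cite[Theorem~1.4]{LZ26} holds for all $d\geq4$, and the bound in \cite[Theorem~1.3]{LZ26} is one, except possibly for cubic sevenfolds.

The other two theorems strengthen the conclusion in the Calabi--Yau case, by describing the equivalence itself.

\begin{theorem}\label{thm:cohomology}
Let $X,Y\subset\PP^{md-1}$ be smooth of degree $d$, with $m\geq2$ and $m(d-2)\geq4$. For every equivalence $\Phi:\Ku(X)\to\Ku(Y)$ there is a unique projective isomorphism $\varphi:X\to Y$ such that $\Phi$ acts on primitive cohomology as $\pm\varphi_*$.
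\end{theorem}

\begin{theorem}\label{thm:gepner}
Let $X,Y\subset\PP^{md-1}$ be smooth of degree $d$, with $m\geq1$ and $m(d-2)\geq3$. For an equivalence $\Phi:\Ku(X)\to\Ku(Y)$ the following are equivalent.
\begin{enumerate}
\item $\Phi$ is standard.
\item $\Phi$ carries some stability condition of Gepner type on $\Ku(X)$ to one of Gepner type on $\Ku(Y)$.
\end{enumerate}
In particular, every autoequivalence fixing a stability condition of Gepner type, up to the action of $\C$, is standard.
\end{theorem}

Here the stability condition plays the part of the K\"ahler class in the strong Torelli theorem for K3 surfaces. Theorem~\ref{thm:gepner} includes cubic sevenfolds and Calabi--Yau hypersurfaces. In both of these cases condition~(ii) is a real restriction, because there are spherical twists: in $\OO_X$ when $m=1$, and in the bundles of Iliev and Manivel \cite{IM14} on a general cubic sevenfold. We have not been able to decide whether it is automatic in the other cases.

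\begin{question}\label{q:standard}
If $m\geq2$ and $m(d-2)\geq4$, is every autoequivalence of $\Ku(X)$ standard?
\end{question}

\subsection{The Calabi--Yau case: the resulting picture}
For $M=md$ with $m\geq2$, the results above compare with \cite{LZ26} as follows.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{>{\raggedright\arraybackslash}p{0.2\textwidth}>{\raggedright\arraybackslash}p{0.26\textwidth}>{\raggedright\arraybackslash}p{0.44\textwidth}}
\toprule
Case & \cite{LZ26} & This paper\\
\midrule
$c\geq4$ & boundedly many partners; one if $d\geq d_0$ & every component as in Theorem~\ref{thm:component} determines $X$; equivalences are described by Theorems~\ref{thm:cohomology} and~\ref{thm:gepner}\\
cubic sevenfolds & boundedly many partners & Theorem~\ref{thm:gepner}; Torelli without condition~(ii) is not proved here\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Outline of the proofs}
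The first-order deformations of $X$ and of $Y$ act on the Hochschild homology of a common component, and the two actions commute. The infinitesimal variation of Hodge structure of a hypersurface is its own centralizer, so the two actions agree. This identifies the $d$-th Veronese subalgebras of the Jacobian rings. The use of the Hochschild action to recover infinitesimal variations follows \cite{Pir24}, and the centralizer statement is in the spirit of \cite{Don83,CD87}.

To recover the Jacobian ring $R$ from its Veronese $B$, we show that the Veronese part of the cotangent complex of $R$, and that of its tensor square, depend only on $B$. Comparing the symmetric square with the exterior square forces an obstruction group to vanish. This identifies the $B$-module generated by the linear forms.

For Theorem~\ref{thm:gepner}, two rotation functors with a common stability condition of Gepner type differ by an element of a finite group $\Gamma$. By induction on the divisors of $d$, we reduce to a subgroup on which a cyclic group generated by $\rho$ acts without fixed points. For $\gamma$ in this subgroup, most of the functors $\rho^a\gamma^{-1}$ are conjugate to $\rho^a$, so the natural transformations $\gamma\to\rho^a$ are known. They satisfy $\binom M2$ linear relations. If $\gamma\neq\Id$, each relation produces a morphism between certain stable objects, and there are not enough such morphisms.

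\subsection{Organization}
Section~\ref{sec:veronese} contains the commutative algebra. Section~\ref{sec:components} proves Theorems~\ref{thm:component} and~\ref{thm:cohomology}. Section~\ref{sec:gepner} proves Theorem~\ref{thm:gepner}; from the earlier sections it uses only Lemma~\ref{lem:ext}(iv).

\section{Reconstruction from the Veronese algebra}\label{sec:veronese}

Let $V$ be a vector space with basis $x_1,\dots,x_M$, let $S=\Sym V$ with maximal ideal $\mm$, and put $k=S/\mm$. Fix $d\geq3$ and a subspace $W\subset S_{d-1}$ spanned by a regular sequence of length $M$. The algebra $R=S/(W)$ is Gorenstein with socle degree $s=M(d-2)$. Put
\[
 N_a=\bigoplus_{j\in\Z}R_{a+jd},\qquad B=N_0,
\]
with $R_{a+jd}$ in degree $j$. Then $N_{a+d}=N_a(1)$, and the graded dual of $N_a$ is $N_{s-a}$. Primes refer to a second set of such data.

\begin{theorem}\label{thm:veronese}
Assume $s\geq3d+2$ and $s'\geq3d'+2$. If $B\simeq B'$ as graded algebras, then $d=d'$ and some linear isomorphism $V\to V'$ carries $W$ to $W'$.
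\end{theorem}

\subsection{The modules $N_a$}
In this section $\Hom$ means morphisms of degree zero in the derived category of graded $B$-modules. Complexes are homologically bounded below, with finite-dimensional homology modules. Put
\[
 t(C)=\sup\{j-i:H_i(C)_j\neq0\},\qquad\text{so that}\qquad t(C[-1])=t(C(-1))=t(C)+1.
\]
A free resolution is \emph{linear} if its $i$-th term is generated in degree $i$. Linearity over Veronese algebras is classical \cite{ERT94,ABH95}, but we also need the following estimate.

\begin{lemma}\label{lem:linear}
For $0<a<d$, the module $N_a$ has a linear resolution $F$, and the cone $C_a$ of $R\otimes_BF\to R(a)$ has $H_i(C_a)$ in $R$-degrees less than $di$.
\end{lemma}

\begin{proof}
By Tate's resolution \cite{Tat57}, $\Tor^R_p(k,k)$ lies in degrees at most $p(d-1)/2$. For $p\geq2$ this is at most $d(p-1)$.

We build $C_a$ one term at a time, starting from $R(a)$. Suppose that its terms in homological degrees $0,\dots,n$ form a complex $C$, the $i$-th term being generated in degree $d(i-1)$ for $i\geq1$. Assume that for $i<n$ the module $H_i(C)$ lies in degrees less than $di$ and not divisible by $d$. Assume also that $H=H_n(C)$ vanishes in the degrees divisible by $d$ and less than $dn$.

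Consider the spectral sequence $\Tor_p^R(H_q(C),k)\Rightarrow H_{p+q}(C\otimes_Rk)$. It filters $H\otimes_Rk$ by subquotients of $H_n(C\otimes_Rk)$ and of $\Tor^R_p(H_{n+1-p}(C),k)$, $p\geq2$. So $H$ is generated in degrees less than $dn$. Adjoin a free module on a basis of $H_{dn}$. The new $n$-th homology vanishes in degree $dn$, hence in all higher degrees, and the new top homology vanishes in degrees at most $dn$. This continues the induction. The resulting complex is exact in degrees divisible by $d$, and its part in these degrees is the resolution $F\to N_a$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $0\leq a<d$.
\begin{enumerate}
\item We have $t(C\tensorL_BN_a)\leq t(C)$. For $0\leq b<d$, the cone of $N_a\tensorL_BN_b\to N_{a+b}$ has $t\leq-1$.
\item If $b+(i+1)d\leq s$, then $\Hom(N_a,N_b[i])$ is $R_{b-a}$ for $i=0$ and zero otherwise.
\item If $b+(t(C)+1)d\leq s$, then $\Hom(C,N_b)=0$.
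\item If $s\geq2d$ and $1\leq b\leq d$, then $\Hom(N_1^{\otimes b},N_b)$ is spanned by multiplication.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) follows from Lemma~\ref{lem:linear}, by taking degrees congruent to $b$ in $C_a$. The dual of the group in~(ii) is the part of degree $s-b$ of $H_i(R\otimes_BF)$, and both $H_i(C_a)$ and $H_{i+1}(C_a)$ vanish in that degree. For~(iii), write $s-b=qd+r$ with $0\leq r<d$. The dual of $\Hom(C,N_b)$ is $H_0(C\tensorL_BN_r)_q$, which is zero by~(i), since $q>t(C)$. For~(iv), part~(i) shows that the map from the $b$-th derived tensor power of $N_1$ to $N_b$ has a cone with $t\leq-1$. By~(iii) the group equals $\Hom(N_b,N_b)$, which is $\C$ by~(ii).
\end{proof}

\subsection{The cotangent complex}
The cotangent complex $\LL_R$ is the Jacobian matrix $W\otimes R(1-d)\to V\otimes R(-1)$. The parts of $\LL_R$ and $\LL_R\otimes_R\LL_R$ in degrees divisible by $d$ are
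\begin{align*}
 K&=[\,W\otimes N_{1-d}\to V\otimes N_{-1}\,],\\
 K_2&=[\,W^{\otimes2}\otimes N_{2-2d}\to(V\otimes W)^{\oplus2}\otimes B(-1)\to V^{\otimes2}\otimes N_{-2}\,],
\end{align*}
with the last terms in homological degree zero.

\begin{lemma}\label{lem:cones}
The natural maps $\LL_B\to K$ and $K\tensorL_BK\to K_2$ have cones with $t\leq1$.
\end{lemma}

\begin{proof}
For the second map apply Lemma~\ref{lem:ext}(i) term by term, using $N_{-1}=N_{d-1}(-1)$ and $N_{1-d}=N_1(-1)$.

The cone of the first map is the part of $\LL_{R/B}$ in degrees divisible by $d$. So it suffices to show that $H_i(\LL_{R/B})$ lies in degrees less than $d(i+2)$. Put $A=R\tensorL_BR$, and let $C$ be the cone of the algebra map
\[
 A\longrightarrow\widetilde A=\prod_{\zeta^d=1}R,\qquad r\otimes r'\longmapsto(\zeta^{\deg r'}rr')_\zeta.
\]
As a complex of modules over the first factor $R$, we have $C=\bigoplus_{0<a<d}C_a(-a)$. Thus $H_i(C)$ lies in degrees less than $d(i+1)$. The complex $(A/R)[1]$ has a model of free $R$-modules whose $i$-th term is generated in degrees less than $di$. The bar construction filters $C\tensorL_AR$ by the complexes $C\otimes_R((A/R)[1])^{\otimes n}$. Hence $H_i(C\tensorL_AR)$ also lies in degrees less than $d(i+1)$.

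Now use the triangle $R\to\widetilde A\tensorL_AR\to C\tensorL_AR$. The relative Hochschild complex $R\tensorL_AR$ is a direct summand of its middle term. In characteristic zero, $\LL_{R/B}[1]$ is a direct summand of $R\tensorL_AR$ \cite[\S8]{Qui70}. So $H_i(\LL_{R/B})$ embeds in $H_{i+1}(C\tensorL_AR)$, which gives the bound.
\end{proof}

\begin{proposition}\label{prop:intrinsic}
Under the hypotheses of Theorem~\ref{thm:veronese}, identify $B$ with $B'$. Then $K\simeq K'$ and $K_2\simeq K_2'$.
\end{proposition}

\begin{proof}
Let $L$ be one of these four complexes. Applied to each term of $L$, Lemma~\ref{lem:ext}(iii) gives $\Hom(C,L)=0$ whenever $t(C)\leq2$. The most restrictive term is $N_{2-2d}[2]$, which requires $3d+2\leq s$. Therefore a morphism whose cone has $t\leq1$ induces a bijection on $\Hom(-,L)$. By Lemma~\ref{lem:cones}, the maps $\LL_B\to K$ and $\LL_B\to K'$ factor uniquely through each other, and the factorizations are inverse isomorphisms. Repeat the argument with $K\tensorL_BK\simeq K'\tensorL_BK'$ in place of $\LL_B$.
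\end{proof}

\subsection{Recovering the linear forms}

\begin{proof}[Proof of Theorem~\ref{thm:veronese}]
Put $P=N'_{-1}=N'_{d'-1}(-1)$. Lemma~\ref{lem:ext}(ii), applied to $R'$, gives
\begin{equation}\label{eq:P}
 \Hom(P,B(-1)[i])=0\ \ (i\leq2),\qquad\Hom(P,K'_2[i])=0\ \ (i\leq1),
\end{equation}
and shows that $V'=\Hom(P,V'\otimes P)\to\Hom(P,K')$ is bijective.

\smallskip\noindent\emph{Step 1: the two squares.} The complex $K_2\simeq K'_2$ is the sum of its symmetric and antisymmetric parts. Their outer terms are $\Lambda^2W\otimes N_{2-2d}$ and $\Sym^2V\otimes N_{-2}$ for the first, and $\Sym^2W\otimes N_{2-2d}$ and $\Lambda^2V\otimes N_{-2}$ for the second. For $i=0,1$, the vanishings~\eqref{eq:P} give
\begin{align*}
 \Lambda^2W\otimes\Ext^{i+1}(P,N_{2-2d})&\simeq\Sym^2V\otimes\Ext^i(P,N_{-2}),\\
 \Sym^2W\otimes\Ext^{i+1}(P,N_{2-2d})&\simeq\Lambda^2V\otimes\Ext^i(P,N_{-2}).
\end{align*}
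Since $\dim V=\dim W$, comparing dimensions yields
\begin{equation}\label{eq:vanish}
 \Hom(P,N_{-2})=\Ext^1(P,N_{-2})=0.
\end{equation}
The differential of $K$ factors through a sum of copies of $N_{-2}$. So~\eqref{eq:vanish} and $K\simeq K'$ give an exact sequence
\[
 0\to V\otimes\Hom(P,N_{-1})\to V'\to W\otimes\Ext^1(P,N_{1-d})\to0.
\]
Thus $M$ divides $M'$, and $M=M'$ by symmetry. From $\dim B_1=\binom{M+d-1}d-M^2$ we get $d=d'$. Moreover,
\begin{equation}\label{eq:one}
 \dim\Hom(P,N_{-1})+\dim\Ext^1(P,N_{1-d})=1.
\end{equation}

\smallskip\noindent\emph{Step 2: $\Ext^1(P,N_{1-d})=0$.} Suppose not. Then $\Hom(P,N_{-1})=0$ by~\eqref{eq:one}. Since $R$ has no socle below degree $s$, it follows that $\Hom(P,N_b)=0$ for all $b<0$. We claim that
\[
 (x_i)_i:\Ext^1(P,N_b)\longrightarrow\Ext^1(P,N_{b+1})^{\oplus M}
\]
is injective for $1-d\leq b\leq-3$. Together with~\eqref{eq:vanish}, this gives a contradiction.

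Write $P=F/\Omega$, with $F$ free and generated in degree one, and $\Omega$ generated in degree two. Let $\eta:\Omega\to N_b$ be such that each $x_i\eta$ extends to $\psi_i:F\to N_{b+1}$. The map $x_i\psi_j-x_j\psi_i$ factors through $P$, so it is zero. The middle cohomology of the Koszul complex $R\to V^*\otimes R\to\Lambda^2V^*\otimes R$ is $\Tor^S_{M-1}(R,k)$, and is represented in $V^*\otimes R_{(M-1)(d-2)}$. The $\psi_i$ send generators to elements of degree at most $d-2$. Hence $\psi_i=x_i\psi$ for some $\psi:F\to N_b$. On the generators of $\Omega$, the values of $\eta-\psi$ are socle elements of degree $b+2d<s$. So $\eta=\psi|_\Omega$, which proves the claim.

\smallskip\noindent\emph{Step 3: conclusion.} By Step~2, the map $V'\otimes N'_{-1}\to K'\simeq K$ lifts to $V\otimes N_{-1}$. Symmetrically, $V\otimes N_{-1}\to K'$ lifts to $V'\otimes N'_{-1}$. The two lifts are inverse to each other, by the bijection following~\eqref{eq:P} and its analogue for $R$. Both $N_{-1}$ and $N'_{-1}$ have endomorphism ring $\C$, so they are isomorphic.

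By Lemma~\ref{lem:ext}(ii), the multiplication map $N_1\to\bigoplus_j\Hom(N_{-1},B(j))$ is bijective in degrees at most one. As $N_1$ is linearly presented, it is determined by these degrees. Hence $N_1\simeq N'_1$, and in particular $V\simeq V'$. By Lemma~\ref{lem:ext}(iv), the two multiplication maps $V^{\otimes d}\to B_1$ are proportional. So $VW=VW'$ in $S_d$. Finally $W=\{h\in S_{d-1}:Vh\subset VW\}$, again because $R$ has no socle in low degree. Therefore $W=W'$.
\end{proof}

\section{Common components of hypersurfaces}\label{sec:components}

\subsection{The Hochschild action}
Let $X=V(f)\subset\PP^{M-1}$ be smooth, with $d\geq3$ and $M\geq5$. We apply Section~\ref{sec:veronese} to the span $W$ of the partial derivatives of $f$, so that $B_1=H^1(X,T_X)$. Put
\[
 \ell=M-2\lceil M/d\rceil,\qquad\nu=d\lceil M/d\rceil-M.
\]
Then $0\leq\nu<d$ and $s=\ell d+2\nu$. The hypothesis of Theorem~\ref{thm:component} on $X$ says precisely that $\ell\geq3$ and $(\ell,\nu)\neq(3,0)$. It implies $s\geq3d+2$.

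The Todd-corrected Hochschild--Kostant--Rosenberg isomorphism identifies the action of $H^1(X,T_X)\subset\HH^2(X)$ on $\HH_*(X)$ with contraction on Hodge cohomology \cite{CRV12}. By the residue description of the latter \cite{CG80},
\begin{equation}\label{eq:hh}
 \HH_*(X)=N_\nu\oplus T
\end{equation}
as a $B$-module. Here $N_\nu$ is the primitive cohomology, with $(N_\nu)_j\subset\HH_{\ell-2j}(X)$. The summand $T\subset\HH_0(X)$ is spanned by the powers of the hyperplane class.

For an admissible subcategory $\cA$ we have $\HH_*(X)=\HH_*(\cA)\oplus\HH_*(\cA^\perp)$ \cite{Kuz09}. Restriction of Hochschild cochains to a full dg subcategory respects cup and cap products. Hence both summands are $\HH^*(X)$-submodules, and the action on the first factors through the graded commutative algebra $\HH^*(\cA)$.

\subsection{Proofs of the Torelli theorems}

\begin{proof}[Proof of Theorem~\ref{thm:component}]
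The projection onto $\HH_*(\cA)$ is $B$-linear and graded. It therefore preserves $N_\nu$, which is generated by $\HH_\ell(X)$. By Lemma~\ref{lem:ext}(ii) it acts on $N_\nu$ as a scalar, and the hypothesis on $\cA$ makes this scalar one. So $N_\nu\subset\HH_*(\cA)$.

In particular $\HH_\ell(Y)\neq0$. So $Y$ has degree and dimension at least three, and its invariants, denoted by primes, satisfy $\ell'\geq3$. The same argument gives $N'_{\nu'}\subset\HH_*(\cA)$. Hence $\ell'=\ell$ and $\dim R'_{\nu'}=\dim R_\nu$. Thus $(\ell',\nu')\neq(3,0)$, and $s'\geq3d'+2$.

The actions of $B_1$ and $B'_1$ on $\HH_*(\cA)$ commute. An element of $B'_1$ maps $\HH_\ell(\cA)$ into $\HH_{\ell-2}(\cA)\subset N_\nu$, so it defines a $B$-linear map $N_\nu\to N_\nu(1)$. By Lemma~\ref{lem:ext}(ii), this map is multiplication by an element of $B_1$. By symmetry,
\begin{equation}\label{eq:same}
 N_\nu=N'_{\nu'}\ \text{ in }\HH_*(\cA),\qquad B_1=B'_1\ \text{ in }\End_\C(N_\nu).
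\end{equation}
The spaces $B_1$ and $B_2$ act faithfully, since $2d+\nu\leq s$, and the same holds for $B'$. Each of $B$ and $B'$ is a quotient of a Veronese ring by linear forms, so it is a quadratic algebra. Thus~\eqref{eq:same} gives $B\simeq B'$. By Theorem~\ref{thm:veronese}, the two Jacobian ideals agree after a change of coordinates. Hypersurfaces with the same Jacobian ideal are projectively isomorphic \cite[Proposition~1.1]{Don83}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cohomology}]
By \cite[Theorem~1.7(i) and Proposition~3.10]{LZ26}, $\Phi$ is a member of a family of equivalences $\Ku(X_u)\simeq\Ku(Y_u)$ over a smooth irreducible variety $U$, which dominates the space of equations on each side. By~\eqref{eq:same}, they induce a flat family of Hodge isometries of primitive cohomology.

The scheme of projective isomorphisms $X_u\to Y_u$ is finite over $U$ \cite{Ben13}. It surjects onto $U$ by Theorem~\ref{thm:component}. It has degree one over the generic point, because a general hypersurface has no nontrivial automorphisms \cite{MM64}. Since $U$ is normal, there is a section $\varphi_u$. For very general $u$, the only Hodge isometries of $H_\prim(X_u,\Q)$ are $\pm1$; see \cite[Remark~0.1]{Voi22}. So the two flat families agree up to sign at such a point, and hence everywhere.

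For uniqueness, let a linear automorphism preserving $f$ act on $N_\nu$ as a scalar. It then acts trivially on $B$, so it acts $B$-linearly on $N_1$. By Lemma~\ref{lem:ext}(iv) it is a scalar on $V$.
\end{proof}

\section{Equivalences and Gepner stability}\label{sec:gepner}

In this section $M=md$ and $c=m(d-2)\geq3$. We identify $\Ku(X)$ with the category $\cC$ of graded matrix factorizations of $f$, so that $\rho$ is the twist $(1)$ \cite{Orl09,BFK14}. Morphisms of functors are morphisms of their kernels. We use two known computations.

First, by \cite[Theorem~5.39]{BFK14} (see also \cite[Proposition~3.10]{LRZ26}),
\begin{equation}\label{eq:sectors}
 \Hom(\Id,\rho^a[b])=\begin{cases}R_{a+bd/2},&b\text{ even},\\0,&b\text{ odd},\end{cases}\qquad\text{unless }\rho^a[b]=[c].
\end{equation}
The transformations are multiplication by polynomials. In particular $\HH^1(\cC)=0$, and $B$ is the subalgebra of $\HH^*(\cC)$ generated by $\HH^2(\cC)$. The functor $\rho$ acts trivially on $B$. It also acts trivially on the line $\HH_c(\cC)\subset H_\prim(X)$, since twisting by $\OO_X(1)$ and mutating through $\OO_X$ fix primitive classes.

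Second, let $k\in\cC$ denote the stabilized residue field. Its twisted endomorphisms form the exterior algebra on $V^*=\Hom(k,k(-1)[1])$, with $\Lambda^rV^*=\Hom(k,k(-r)[r])$. The $d$-fold Massey product of $\theta\in V^*$ is $f(\theta)\in\Hom(k,k(-d)[2])=\C$, up to a universal sign \cite{Dyc11}. In particular
\begin{equation}\label{eq:nolow}
 \Hom(k,k(-r)[1])=0\qquad(r\geq2),
\end{equation}
so this Massey product has no indeterminacy.

\subsection{Equivalences and the residue field}
A finitely generated graded $S$-module $N$ defines an endofunctor $T_N=N\tensorL_S-$ of $\cC$, and $T_{S(a)}=\rho^a$. The Koszul resolution filters $T_k$ by the functors $\Lambda^rV\otimes\rho^{-r}[r]$. For an autoequivalence $\gamma$ put
\[
 G^{a,b}=\bigoplus_{j\in\Z/d}\Hom\bigl(\gamma(k(j)),k(j+a)[b]\bigr).
\]
Let $\theta_1,\dots,\theta_M\in V^*$ be dual to $x_1,\dots,x_M$.

\begin{lemma}\label{lem:T}
\leavevmode
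\begin{enumerate}
\item The object $T_kE$ is a direct sum of the objects $k(j)[l]$, $0\leq j<d$, with multiplicities $\dim\Hom(E,k(j)[l])$. Every nonzero map $E\to k(j)[l]$ is the composite of $E\to T_kE$ and a split epimorphism.
\item We have $\Hom(\gamma,\rho^aT_k[b])=G^{a,b}$. Up to sign, the connecting map of the extension $\mm^r/\mm^{r+2}$ sends $p\otimes(c_j)\in S_r\otimes G^{0,0}$ to the element of $S_{r+1}\otimes G^{-1,1}$ with components
\begin{equation}\label{eq:boundary}
 \sum_ipx_i\otimes\bigl(\theta_i\circ c_j-c_{j-1}[1]\circ\gamma(\theta_i)\bigr).
\end{equation}
\item Fix $a$, and let $I=(x_1^q,\dots,x_M^q)$ with $q$ a large multiple of $d$. Then $\Hom(\gamma,\rho^a)=\Hom(\gamma,\rho^aT_{S/I})$. The objects $k(j)$ split-generate $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota$ be the inclusion of the origin, so that $T_k=\iota_*\iota^*$. Graded factorizations of zero on a point form $d$ orthogonal copies of $\Db(\C)$, and $\iota_*$ sends their generators to the $k(j)$. Adjunction gives~(i), and also $\Hom(\gamma,\iota_*\iota^*)=\Hom(\gamma\iota_*,\iota_*)$. The latter evaluates a transformation at $k(j)$ and composes with the augmentation $\mu:k\tensorL_Sk\to k$. On the Koszul complex one has
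\[
 \mu\circ(\theta\otimes1)+\mu\circ(1\otimes\theta)=\theta\circ\mu.
\]
With naturality, this gives~\eqref{eq:boundary} for $r=0$. Multiplication by $p$ gives the general case.

The cone of $\Id\to T_{S/I}$ is filtered by sums of the shifts $[i-2qi/d]$, $i\geq1$. This gives the equality in~(iii), since $\Hom(\gamma,\rho^a[l])=0$ for $l\ll0$. For large $q$ the $x_i^q$ act as zero, so every $E$ is a summand of $T_{S/I}E$. This proves generation.
\end{proof}

\begin{proposition}\label{prop:standard}
Let $\Phi:\cC\to\cC'$ be an equivalence, where $\cC'$ is attached to a second smooth form $g$ of the same degree in $M$ variables. If $\Phi(k(j))\simeq k(j)$ for all $j$, or if $\Phi\rho\simeq\rho\Phi$, then $\Phi$ is standard.
\end{proposition}

\begin{proof}
If $\Phi$ commutes with $\rho$, it identifies the spaces $\Hom(\Id,\rho)$ of linear forms. Then all linear forms act as zero on $\Phi(k)$, so $\Phi(k)$ is a summand of $T_k\Phi(k)$. It is indecomposable, hence of the form $k(a)[b]$. Composing with $\rho^{-a}[-b]$ reduces us to the first case.

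Choose isomorphisms $c_j:\Phi(k(j))\to k(j)$ with $c_{j+d}=c_j[2]$. On $\Hom(k(j),k(j-1)[1])$ the functor induces linear isomorphisms $A_j:V^*\to V'^*$. From $\theta^2=0$ we get $A_{j-1}\theta\wedge A_j\theta=0$ for all $\theta$, so the $A_j$ are proportional. After rescaling the $c_j$ they all equal one map $A$. Exact functors preserve Massey products, so $g(A\theta)=f(\theta)$. Thus $A$ defines a projective isomorphism $\varphi$.

For $\gamma=\varphi_*^{-1}\Phi$, the $c_j$ define a transformation $\gamma\to T_k$, and~\eqref{eq:boundary} vanishes. So this transformation lifts to $T_{S/\mm^2}$. The obstructions to lifting it further, along the $\mm$-adic filtration of $S/I$, lie in sums of the groups $G^{-r,1}$ with $r\geq2$. These vanish by~\eqref{eq:nolow}. Lemma~\ref{lem:T}(iii) now gives a transformation $\gamma\to\Id$ with value $c_j$ on $k(j)$. It is an isomorphism on generators, hence an isomorphism.
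\end{proof}

\subsection{Bounds from stability}
Fix a stability condition $\sigma=(Z,\cP)$ of Gepner type on $\cC$. The functor $\rho^a[b]$ raises phases by $b+2a/d$.

\begin{lemma}\label{lem:stable}
The object $k$ is stable. Let $E$ be stable, with the same phase and central charge as $k(j)$. Then
\[
 \sum_{0\leq i<d}\ \sum_l\dim\Hom(E,k(i)[l])\leq2^M,\qquad
 \dim\Hom(E,k(j+2)[-1])\leq\begin{cases}0,&d\geq5,\\1,&d=4,\\M+1,&d=3.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $F$ be a stable subobject, of the same phase $\phi$, of the first Harder--Narasimhan factor of $k$. The cone $Q$ of $F\to k$ has phases at most $\phi$. The cone of $F\to T_kF$ has phases greater than $\phi$, by the Koszul filtration. Factor $F\to k$ through a split epimorphism $T_kF\to k$. The composite $T_kF\to k\to Q$ vanishes on $F$, so it is zero. Hence $k\to Q$ is zero, and $k\simeq F$.

Mass is subadditive in triangles \cite[Proposition~3.3]{Ike21}. So $T_kE$ has mass at most $2^M|Z(k)|$, and Lemma~\ref{lem:T}(i) gives the first bound.

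Now let $\phi$ be the phase of $E$. The object $k(j+2)[-1]$ is stable of phase $\phi+4/d-1$, which settles $d\geq4$. For $d=3$, use the heart $\cP((\phi-\frac13,\phi+\frac23])$. It carries a nonnegative additive function whose value on a semistable object $F$ of phase $\psi$ is $|Z(F)|\sin\pi(\phi+\frac23-\psi)$. The Koszul factors $\Lambda^rV\otimes E(-r)[r]$ of $T_kE$ have phases $\phi+r/3$. By the long exact cohomology sequences, the value of this function on $H^0(T_kE)$ is at most
\[
 |Z(k)|\bigl(\sin\tfrac{2\pi}3+M\sin\tfrac\pi3\bigr).
\]
Each summand $k(j+2)[-1]$ of $T_kE$ contributes $|Z(k)|\sin\frac\pi3$. So there are at most $M+1$ of them.
\end{proof}

Let $\Gamma$ be the group of isomorphism classes of autoequivalences of $\cC$ that fix $\sigma$ and act trivially on $\HH^2(\cC)$ and on $\HH_c(\cC)$. It is normalized by $\rho$ and centralized by $\rho^d$.

\begin{lemma}\label{lem:finite}
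The group $\Gamma$ is finite, and its only standard element is the identity.
\end{lemma}

\begin{proof}
Let $E=\bigoplus_{0\leq j<d}k(j)$. By Lemma~\ref{lem:stable} and Serre duality, the spaces $\Hom(E,\gamma E[l])$ have bounded dimension and vanish outside a bounded range of $l$, uniformly in $\gamma\in\Gamma$. For a smooth proper dg category, the objects whose cohomology on a generator satisfies such bounds form a stack of finite type \cite[Proposition~3.20]{TV07}. Apply this to the category of kernels. The kernel of an autoequivalence has $\Ext^1=\HH^1(\cC)=0$, so it is an open point. There are finitely many such points.

Suppose that $\varphi_*\rho^a[b]\in\Gamma$. Then $\varphi$ acts trivially on $B$, hence as a scalar on $N_1$ by Lemma~\ref{lem:ext}(iv). So $\varphi$ is the identity. The action on $\HH_c(\cC)$ shows that $b$ is even, and the action on phases gives $a=-bd/2$. Hence $\rho^a[b]\simeq\Id$.
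\end{proof}

\subsection{The stabilizer}

\begin{proposition}\label{prop:trivial}
The group $\Gamma$ is trivial.
\end{proposition}

\begin{proof}
For $e\mid d$, let $\Gamma_e$ be the centralizer of $\rho^e$ in $\Gamma$. Since $\Gamma_d=\Gamma$, it suffices to prove by induction on $e$ that $\Gamma_e$ is trivial. For $e=1$ this follows from Proposition~\ref{prop:standard} and Lemma~\ref{lem:finite}. Let $e>1$ and $\gamma\in\Gamma_e$.

\smallskip\noindent\emph{Step 1: transformations from $\gamma$ to $\rho^a$.} Suppose that $e\nmid a$. An element of $\Gamma_e$ commuting with $\rho^a$ lies in $\Gamma_{\gcd(a,e)}$, so it is trivial. The self-map $h\mapsto h\rho^ah^{-1}\rho^{-a}$ of the finite set $\Gamma_e$ is therefore injective, hence bijective. So $\rho^a\gamma^{-1}$ is conjugate to $\rho^a$ by an element of $\Gamma_e$. That element acts trivially on $B$. By~\eqref{eq:sectors} we obtain isomorphisms of $B$-modules
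\begin{equation}\label{eq:Ha}
 H_a:=\bigoplus_j\Hom(\gamma,\rho^{a+jd})\simeq N_a\qquad(e\nmid a).
\end{equation}
For $v\in V$, let $y_v:\gamma\to\rho$ be the corresponding element of $H_1$.

\smallskip\noindent\emph{Step 2: the relations.} We claim that
\begin{equation}\label{eq:symmetric}
 u\,y_v=v\,y_u\quad\text{in }\Hom(\gamma,\rho^2)\qquad(u,v\in V).
\end{equation}
If $e\geq3$, then~\eqref{eq:Ha} turns the product $N_1\otimes_BH_1\to H_2$ into a map $N_1\otimes_BN_1\to N_2$. This is symmetric by Lemma~\ref{lem:ext}(iv).

If $e=2$, conjugation by $\rho$ is an involution of $\Gamma_2$ with no nontrivial fixed point. So it inverts $\gamma$, and the order $p$ of $\gamma$ is odd. Put $r_i=\rho\gamma^{-i}$. Then
\[
 r_ir_{i+1}r_i^{-1}=r_{i-1},\qquad r_ir_{i+1}=\rho^2\gamma^{-1}.
\]
By Step~1, each module $\bigoplus_j\Hom(\Id,r_i[2j])$ is isomorphic to $N_1$, and the isomorphism is unique up to a scalar. Horizontal composition defines bilinear maps
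\[
 \mu_i:V\times V=\Hom(\Id,r_i)\times\Hom(\Id,r_{i+1})\longrightarrow\Hom(\Id,\rho^2\gamma^{-1}),
\]
with $\mu_0(u,v)=u\,y_v$. Conjugation by $r_i$ is $B$-linear, so it induces a scalar on $V$. The interchange law therefore shows that $\mu_i(u,v)$ is a constant multiple of $\mu_{i-1}(v,u)$. After $p$ steps we find $\mu_0(u,v)=\lambda\mu_0(v,u)$ for a constant $\lambda$. If $\lambda\neq1$, then $u\,y_u=0$ for all $u$. The $d$-th horizontal power of $y_u:\Id\to r_1$ is a nonzero multiple of $u^d\in B_1$. So $u^{2d}=0$ for all $u$, contrary to $B_2\neq0$. This proves~\eqref{eq:symmetric}.

\smallskip\noindent\emph{Step 3: restriction to the residue field.} Assume $\gamma\neq\Id$. By Proposition~\ref{prop:standard} and Lemma~\ref{lem:finite}, $\gamma(k(j))\not\simeq k(j)$ for some $j$. For every $j$ these two objects are stable of the same phase. So each summand of $G^{0,0}$ is zero or spanned by an isomorphism, and at least one is zero. Also $G^{a,0}=0$ for $a<0$.

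We claim that the restriction $\Hom(\gamma,\rho)\to G^{1,0}$, $y\mapsto\bar y$, is injective. By Lemma~\ref{lem:T}(iii), an element of its kernel lifts to $\rho T_{\mm/I}$. The image $\sum_jv_j\otimes c_j\in V\otimes G^{0,0}$ of the lift is killed by the connecting map. If this image were nonzero, we could choose $j$ with $v_j\otimes c_j\neq0$ and $v_{j-1}\otimes c_{j-1}=0$. The $j$-th component of~\eqref{eq:boundary} would be $\sum_iv_jx_i\otimes\theta_ic_j$, which is nonzero. So the image vanishes, and the element lifts to $\rho T_{\mm^2/I}$. There are no nonzero maps from $\gamma$ to this functor, because $G^{a,0}=0$ for $a<0$. The claim follows.

\smallskip\noindent\emph{Step 4: counting.} Consider the exact sequence
\[
 G^{2,-1}\longrightarrow V\otimes G^{1,0}\longrightarrow\Hom(\gamma,\rho^2T_{S/\mm^2}).
\]
The second arrow sends $u\otimes\bar y_v$ to the class of $u\,y_v$. By~\eqref{eq:symmetric}, its kernel contains the elements $u\otimes\bar y_v-v\otimes\bar y_u$. By Step~3 these span a copy of $\Lambda^2V$. Hence
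\[
 \dim G^{2,-1}\geq\binom M2.
\]
By Lemma~\ref{lem:stable}, the left side is zero for $d\geq5$. It is at most $4$ for $d=4$, where $M\geq8$. It is at most $3(M+1)$ for $d=3$, where $M\geq9$. Each case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gepner}]
A standard equivalence commutes with rotation, so it preserves the Gepner property. Stability conditions of Gepner type exist by \cite[Theorem~1.2]{ALT26}. Thus~(i) implies~(ii).

Conversely, suppose that $\sigma$ and $\Phi(\sigma)$ are of Gepner type. The functors $\rho$ and $\Phi^{-1}\rho\Phi$ act on $\sigma$ in the same way, and both act trivially on $\HH^2(\cC)$ and $\HH_c(\cC)$. So $\Phi^{-1}\rho\Phi\rho^{-1}\in\Gamma$. Proposition~\ref{prop:trivial} gives $\Phi\rho\simeq\rho\Phi$, and $\Phi$ is standard by Proposition~\ref{prop:standard}.
\end{proof}

\end{document}
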